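\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\lcm}{\operatorname{lcm}}

\title{Logarithms of algebraic numbers at real and $p$-adic places:\\
an inequality of Mahler--Ridout type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound how well a rational number can approximate numbers $\alpha+\log a$, with $\alpha$
and $a$ algebraic, at finitely many real and $p$-adic places at once. The exponents depend
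only on the rank $r$ of a group of conjugate ratios. In particular a non-zero $p$-adic
logarithm $\log_pa$ of an algebraic $a\in\Z_p^\times$ has irrationality exponent at most
$r+2\le\deg a+1$, and exactly $2$ if $a$ is rational. For approximations whose denominators
are composed of fixed primes the rank cancels, and the exponent is best possible for all
$\alpha$ and $a$. For unrestricted denominators and $r>0$ the expected $p$-adic exponent $2$
is not reached.
\end{abstract}

\section{Introduction}

For a place $v$ of $\Q$ let $|\cdot|_v$ be the usual absolute value and $\C_v$ the completion
of an algebraic closure of $\Q_v$. Write $\log^+=\max(0,\log)$, and let
$h(x)=\sum_v\log^+|x|_v$ be the height of $x\in\Q$. The irrationality exponent of
$\xi\in\Q_p\setminus\Q$ is
\[
 \mu_p(\xi)=\sup\{\nu:\ |\xi-x|_p<e^{-\nu h(x)}\text{ for infinitely many }x\in\Q\}.
\]

Let $\cA\subset\Qb\times\Qb^\times$ be a finite non-empty set, stable under
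$\operatorname{Gal}(\Qb/\Q)$. Its \emph{rank} $r(\cA)$ is the rank of the subgroup of
$\Qb\times\Qb^\times$ generated by
\[
 (\alpha-\alpha',\ a/a'),\qquad(\alpha,a),(\alpha',a')\in\cA .
\]
Thus $r(\cA)\le\#\cA-1$. When $\cA$ is the set of conjugates of $(0,a)$, this is the rank
$r(a)$ of conjugate ratios introduced in \cite{C}.

A \emph{target for $\cA$ at $v$} is a number $\lambda=\iota(\alpha)+\ell\in\C_v$, where
$(\alpha,a)\in\cA$, the map $\iota:\Qb\to\C_v$ is an embedding, and $\ell$ is a logarithm of
$\iota(a)$. For $v=\infty$ any $\ell$ with $e^\ell=\iota(a)$ is allowed. For $v=p$ we require
$|\iota(a)|_p=1$ and take $\ell=\log_p\iota(a)$.

\begin{theorem}\label{thm:main}
Let $r=r(\cA)$, let $S,S'$ be finite sets of places of $\Q$, and for $v\in S$ let $\lambda_v$
be a target for $\cA$ at $v$. For every $\epsilon>0$, all but finitely many $x\in\Q$ satisfy
\begin{equation}\label{eq:main}
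 \sum_{v\in S}\log^+\frac1{|x-\lambda_v|_v}+(r+1)\sum_{v\in S'}\log^+|x|_v
 \ \le\ (r+2+\epsilon)\,h(x).
\end{equation}
\end{theorem}

Below, $\operatorname{dist}(\cdot,\Z)$ is the distance to the nearest integer.

\begin{corollary}\label{cor:main}
Let $\epsilon>0$.
\begin{enumerate}
\item If $a\in\Z_p^\times$ is algebraic of degree $d$ and is not a root of unity, then
\[
 2\le\mu_p(\log_pa)\le r(a)+2\le d+1 .
\]
For example, $\mu_p(\log_p2)=2$ for odd $p$, and
$\mu_{11}\bigl(\log_{11}\frac{1+\sqrt5}2\bigr)\le3$.
\item In the setting of the theorem, fix a finite set of primes. All but finitely many
$x\in\Q$ whose denominator has no other prime factor satisfy
\[
 \prod_{v\in S}\min(1,|x-\lambda_v|_v)\ge e^{-(1+\epsilon)h(x)} .
\]
\item Let $\xi=\alpha+\log a$ be irrational, with $\alpha$ and $a>0$ real algebraic of any
degree, and let $g>g'\ge1$ be coprime integers. Then
$\operatorname{dist}(\xi\,(g/g')^n,\Z)>e^{-\epsilon n}$ for all large $n$.
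\item Let $\xi=\alpha+\log_pa$, with $\alpha\in\Z_p$ and $a\in\Z_p^\times$ algebraic. Then
$|\xi-n|_p\ge|n|^{-1-\epsilon}$ for all integers $n$ with $|n|$ large.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take $S=\{p\}$ and $S'=\emptyset$. The number $\log_pa$ is irrational \cite{M32}, so the
box principle gives the lower bound.

(2) Let $S'$ consist of $\infty$ and the given primes. The second sum in \eqref{eq:main} is
then $h(x)$.

(3) Let $N$ be an integer nearest to $\xi(g/g')^n$, and put $x=N(g'/g)^n$. Then
$h(x)\le n\log g+O(1)$, and $h(x)\to\infty$ because $x\to\xi$. Let $\cA$ consist of $(0,1)$
and the conjugates of $(\alpha,a)$. Use the target $\xi$ at $\infty$ and the target $0$ at
the primes dividing $g'$. If the distance is at most $e^{-\epsilon n}$, the product in (2) is
at most $g^{-n}e^{-\epsilon n}$. For large $n$ this contradicts (2), applied with a smaller
$\epsilon$.

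(4) Apply (2) with $S=\{p\}$ and the empty set of primes.
\end{proof}

Truncating a digit expansion shows that the exponent $1$ in (2) and (4) cannot be lowered.
Part (3) with $g'=1$ says that a run of zeros starting at the $n$-th base-$g$ digit of $\xi$
has length $o(n)$. Part (4) says the same for the Hensel expansion of an irrational $\xi$.

\paragraph{Relation to earlier work.}
For algebraic targets, inequalities of this kind go back to Ridout \cite{R57,R58}, and the
deduction of (3) is Mahler's \cite{M57}. The $p$-adic theory of linear forms in logarithms
gives effective bounds, with exponents that depend on $p$ and on the heights of the algebraic
numbers involved; see \cite{KY}.

Interpolation determinants with separated weights were introduced in OpenAI's proof that $\pi$
has irrationality exponent $2$ \cite{O}. They were adapted to complex logarithms in
\cite{LJZ,L}. Chudnovsky \cite{C} then used a box of products of conjugates to obtain the
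bound $r(a)+2$ at the real place; see \cite{CC} for linear forms. Our centers are a variant of
his, and we take the interpolation theorem from \cite{L}.

At the real place alone, and without the sum over $S'$, more is already known. A theorem of
OpenAI, which I know through its statement in \cite[Section~4]{G}, gives exponent $2$ for
every real irrational number in the field generated by iterated integrals on curves. That
statement does not involve finite places. For $\pi$, the base-$b$ exponent and an analogue of
Ridout's theorem are treated in \cite{B,Y}. I claim no priority for the idea of gaining at
the primes of the denominator in this method. What is added here is the treatment of
$p$-adic targets, and of restricted denominators, for algebraic numbers of any degree.

\paragraph{The idea.}
We use $Q^{r+1}$ centers $(b,\ kx_1-\alpha,\dots,kx_m-\alpha)$, where the $x_i$ are rational
approximations. At a place where the $x_i$ are near a target, the centers lie close to
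$O(Q^r)$ logarithmic curves, as in \cite{C}. This makes the rows of the determinant about $Q$
times too numerous to be numerically independent. At a place where the $x_i$ are large, the
last $m$ coordinates of a center depend essentially only on $k$. The rows are then about
$Q^{r+1}$ times too numerous. The interpolation theorem requires a volume ratio of $Q^{r+2}$.
The exponents $1$, $r+1$, $r+2$ become the coefficients in \eqref{eq:main}. In particular, the
extra centers needed for the conjugates cost nothing when the denominators are composed of
fixed primes.

\paragraph{What is not proved.}
One expects \eqref{eq:main} to hold with $r$ replaced by $0$, which would give
$\mu_p(\log_pa)=2$ throughout Corollary~\ref{cor:main}(1). I have not been able to prove
this. The paper extends the method of \cite{C} and does not remove its loss for unrestricted
denominators. The results are ineffective, and they have not been formally verified.

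\section{Ranks}\label{sec:ranks}

Let $L$ be a Galois number field containing the coordinates of the elements of $\cA$. For
$v\in S$ write $\lambda_v=\iota_v(\alpha_v)+\ell_v$, where $(\alpha_v,a_v)\in\cA$ and $\ell_v$
is a logarithm of $\iota_v(a_v)$. Let
\[
 \Pi\subset\Z\times L\times L^\times
\]
be generated by the triples $(1,\alpha,a)$ with $(\alpha,a)\in\cA$. We write its group law
additively, and its elements as $\pi=(k_\pi,\alpha_\pi,b_\pi)$. The map $k:\Pi\to\Z$ is onto,
and its kernel is generated by the differences of the generators. So $\ker k$ has rank $r$,
and $\Pi$ has rank $r+1$.

\begin{lemma}\label{lem:normal}
In proving Theorem~\ref{thm:main} we may assume that $\Pi$ is torsion-free, and that
\[
 |\ell_p|_p\le p^{-4},\qquad\exp\ell_p=\iota_p(a_p)\qquad\text{for each prime }p\in S .
\]
\end{lemma}

\begin{proof}
For an integer $N\ge1$, replace $(\alpha,a)$, $\ell_v$ and $x$ by $(N\alpha,a^N)$, $N\ell_v$
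and $Nx$. The rank is unchanged. Each term of \eqref{eq:main} changes by a bounded amount,
which is absorbed by changing $\epsilon$. The group $\Pi$ becomes $N\Pi$, and this is
torsion-free if $N$ kills the roots of unity of $L$. Finally, $\iota_p(a_p)$ is a unit in a
finite extension of $\Q_p$. Its $N$-th power is therefore as close to $1$ as we wish when $N$
is sufficiently divisible.
\end{proof}

We make these assumptions from now on.

\section{Inputs}\label{sec:inputs}

Let $w_0,w_1,\dots,w_m,v_0$ and $\theta<1$ be positive rationals. For
$\gamma\in\Z_{\ge0}^m$ put $w\cdot\gamma=\sum_{i\ge1}w_i\gamma_i$ and
$|\gamma|=\sum_i\gamma_i$. Given $Z$ centers
$(b_\zeta,c_{\zeta1},\dots,c_{\zeta m})\in\C^\times\times\C^m$ and an integer $H\ge1$, define
the \emph{interpolation matrix} as follows. Its columns are the $(j,\gamma)$ with
$w_0j+w\cdot\gamma\le H$. Its rows are the $(\zeta,s,\beta)$ with
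$v_0s+w\cdot\beta/\theta<H$. Here $j,s\in\Z_{\ge0}$ and $\gamma,\beta\in\Z_{\ge0}^m$. Its
entries are the coefficients
\begin{equation}\label{eq:entry}
 [t^su^\beta]\ b_\zeta^j(1+t)^j\prod_{i=1}^m\bigl(c_{\zeta i}+\log(1+t)+u_i\bigr)^{\gamma_i}.
\end{equation}

The following is \cite[Theorem~5.1]{L}, restated in \cite[Theorem~3.1]{C}, in the case where
any number of centers may have the same first coordinate.

\begin{theorem}\label{thm:interp}
Fix $m,Z,w_0,v_0,\theta$ with $Z\theta^m<1$ and $Z(w_0/v_0)\theta^m<1$. Suppose that each of
$w_1,\dots,w_m$ exceeds a certain threshold, which depends only on these data and on the
preceding weights. Suppose also that $c_{\zeta i}\ne c_{\zeta'i}$ for every $i$ whenever
$\zeta\ne\zeta'$ and $b_\zeta=b_{\zeta'}$. Then the rows of the interpolation matrix are
linearly independent for all large $H$ divisible by a suitable positive integer.
\end{theorem}

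The thresholds do not depend on the centers.

\begin{lemma}[{\cite[Lemma~6.1]{L}}]\label{lem:trunc}
Put $T_i=\lceil w_i/(\theta v_0)\rceil$ and $G_i(t)=\sum_{1\le n<T_i}(-1)^{n+1}t^n/n$. A minor
that uses all the rows is unchanged if, for each $i$, $\log(1+t)$ is replaced by $G_i(t)$ in
the $i$-th factor of \eqref{eq:entry}.
\end{lemma}

Let $D_i=\lcm(1,\dots,T_i-1)$, with $D_i=1$ if $T_i=1$. Chebyshev's estimate
$\log\lcm(1,\dots,n)\le2n$ gives
\begin{equation}\label{eq:lcm}
 \log D_i\le\frac{2w_i}{\theta v_0}.
\end{equation}

\section{The centers}\label{sec:centers}

Fix a basis of $\Pi$, and let $\|\pi\|$ be the largest absolute value of a coordinate of
$\pi$. Choose a finite set of places $S_0\supset S\cup S'\cup\{\infty\}$ such that
\begin{equation}\label{eq:outside}
 |\tau\alpha_\pi|_v\le1,\qquad|\tau b_\pi|_v=1\qquad
 (v\notin S_0,\ \pi\in\Pi,\ \tau:L\to\C_v).
\end{equation}
This is possible because $\Pi$ is finitely generated. For $v\in S_0$ we have
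\begin{equation}\label{eq:inside}
 |k_\pi|+|\tau\alpha_\pi|_v=O(1+\|\pi\|),\qquad\log|\tau b_\pi|_v=O(\|\pi\|).
\end{equation}
For an integer $Q\ge1$ let $B\subset\Pi$ be the set of the $Q^{r+1}$ elements whose
coordinates lie in $\{0,\dots,Q-1\}$. The integer $k_\pi$ takes $O(Q)$ values on $B$.

\begin{proposition}\label{prop:centers}
Let $v\in S$ and let $\tau:L\to\C_v$ be any embedding. There is a map $\pi\mapsto\pi'$ from
$B$ to $\Pi$, taking $O(Q^r)$ values, such that $\|\pi'\|=O(Q)$ and, for all $x\in\Q$,
\[
 \tau b_\pi=\tau b_{\pi'}\exp(k_\pi\ell_v),\qquad
 k_\pi x-\tau\alpha_\pi=k_\pi\ell_v-\tau\alpha_{\pi'}+k_\pi(x-\lambda_v).
\]
\end{proposition}

\begin{proof}
Since $L/\Q$ is Galois and $\cA$ is Galois-stable, some $(\alpha,a)\in\cA$ satisfies
\[
 \tau\alpha=\iota_v(\alpha_v)=\lambda_v-\ell_v,\qquad\tau a=\iota_v(a_v)=\exp\ell_v .
\]
Put $\pi'=\pi-k_\pi\cdot(1,\alpha,a)$. Both identities follow. The element $\pi'$ has size
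$O(Q)$ and lies in $\ker k$, a lattice of rank $r$. So it has $O(Q^r)$ possible values.
\end{proof}

\section{The construction}\label{sec:construction}

Suppose that \eqref{eq:main} fails for infinitely many $x$. Discard those equal to some
$\lambda_v$. Pass to a subsequence along which every summand on the left, divided by $h(x)$,
converges in $[0,\infty]$. We obtain finite numbers $\nu_v,\nu'_v\ge0$, equal to zero outside
$S$ and $S'$ respectively, such that
\begin{equation}\label{eq:violation}
 \nu+(r+1)\nu'>r+2,\qquad\text{where }\nu=\sum_v\nu_v,\quad\nu'=\sum_v\nu'_v ,
\end{equation}
and such that infinitely many $x\in\Q$ satisfy
\begin{equation}\label{eq:approx}
 |x-\lambda_v|_v\le e^{-\nu_vh(x)}\ \text{ if }\nu_v>0,\qquad
 |x|_v\ge e^{\nu'_vh(x)}\ \text{ if }\nu'_v>0 .
\end{equation}
For each $v$, at most one of $\nu_v$ and $\nu'_v$ is positive. From now on, constants implied
by $O(\cdot)$ depend only on the data fixed up to this point. They do not depend on $Q$ or on
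any parameter chosen below.

\paragraph{Parameters.}
Fix a rational $y\in(0,1)$ with $\theta:=y^{r+2}\ge1/2$, and real numbers $A,A'$ with
\begin{equation}\label{eq:A}
 \theta<A<y^{r+1},\qquad\theta<A'<y .
\end{equation}
For an integer $m\ge2$ with $y^{-m}\ge4$ put
\[
 Q=\lfloor y^{-m}/2\rfloor\ge y^{-m}/4,\qquad Z=Q^{r+1},\qquad v_0=m,\qquad w_0=mQ .
\]
Then $Z\theta^m\le Z(w_0/v_0)\theta^m=(Qy^m)^{r+2}<1$.

\paragraph{Approximations.}
Let $\pi_1\ne\pi_2$ be elements of $B$ with $b_{\pi_1}=b_{\pi_2}$. Then
$k_{\pi_1}x-\alpha_{\pi_1}=k_{\pi_2}x-\alpha_{\pi_2}$ for at most one $x$. Avoiding these
finitely many values, choose solutions $x_1,\dots,x_m$ of \eqref{eq:approx} one after another,
so that $w_i=\lceil h(x_i)\rceil$ exceeds both $m\log(2Q)$ and the threshold in
Theorem~\ref{thm:interp}. Every row and column index then satisfies
\begin{equation}\label{eq:small}
 s\le H/m,\qquad jQ\le H/m,\qquad|\gamma|\log(2Q)\le H/m .
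\end{equation}

\paragraph{The minor.}
Take the centers $(b_\pi,\ k_\pi x_1-\alpha_\pi,\dots,k_\pi x_m-\alpha_\pi)$ for $\pi\in B$.
The entry in row $(\pi,s,\beta)$ and column $(j,\gamma)$ is zero unless $\beta\le\gamma$, and
then equals
\begin{equation}\label{eq:entry2}
 \binom\gamma\beta[t^s]\ b_\pi^j(1+t)^j\prod_i
 \bigl(k_\pi x_i-\alpha_\pi+\log(1+t)\bigr)^{\gamma_i-\beta_i}\ \in L .
\end{equation}
Apply Theorem~\ref{thm:interp} through any complex embedding of $L$. For arbitrarily large
$H$ we get a non-zero minor $\Delta\in L$ that uses all $M$ rows. The symbol $o(1)$ refers to
$H\to\infty$ along these values, with everything else fixed. Put
\[
 J_i=\sum_{\text{columns of }\Delta}\gamma_i-\sum_{\text{rows}}\beta_i,\qquad
 \bar b=\frac1{MH}\sum_{\text{rows}}w\cdot\beta .
\]
Some term in the expansion of $\Delta$ is non-zero, so $J_i\ge0$. Also
\begin{equation}\label{eq:J}
 \sum_iJ_i\,h(x_i)\le\sum_iJ_iw_i\le MH(1-\bar b).
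\end{equation}
Counting lattice points in simplices gives, for fixed $\sigma>0$,
\begin{equation}\label{eq:counts}
 M\sim\frac{Z\theta^mH^{m+1}}{(m+1)!\,v_0\prod_{i\ge1}w_i},\qquad
 \#\{\delta\in\Z^m_{\ge0}:w\cdot\delta<\sigma H\}\sim\frac{\sigma^mH^m}{m!\prod_{i\ge1}w_i},
 \qquad\bar b\to\frac{m\theta}{m+1}.
\end{equation}
In particular $\log M!=o(MH)$.

\section{Bounds without cancellation}\label{sec:arith}

For a place $v$ and an embedding $\tau:L\to\C_v$ put
\[
 \Phi_{v,\tau}=\frac1{MH}\Bigl(\log|\tau\Delta|_v-\sum_iJ_i\log^+|x_i|_v\Bigr).
\]
Let $\Phi_v$ be the average of $\Phi_{v,\tau}$ over the $[L:\Q]$ embeddings.

\begin{lemma}\label{lem:arith}
We have $\displaystyle\sum_{v\in S_0}\Phi_v\ge-(1-\bar b)-\frac4m$.
\end{lemma}

\begin{proof}
The product formula and \eqref{eq:J} give $\sum_v\Phi_v\ge-(1-\bar b)$, where the sum is over
all places. For $p\notin S_0$, compute $\Delta$ with the truncated logarithms of
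Lemma~\ref{lem:trunc}. By \eqref{eq:outside}, each entry has absolute value at most
\[
 \prod_i\bigl(\max(1,|x_i|_p)\,|D_i|_p^{-1}\bigr)^{\gamma_i-\beta_i}.
\]
Hence $MH\Phi_p\le\sum_iJ_i\log|D_i|_p^{-1}$. Summing over $p\notin S_0$ and using
\eqref{eq:lcm} and \eqref{eq:J}, we get $\sum_{p\notin S_0}\Phi_p\le2/(\theta v_0)\le4/m$.
\end{proof}

For a power series $f=\sum f_nt^n$ over $\C_v$, let $\|f\|_\rho$ be $\sum_n|f_n|_v\rho^n$ if
$v=\infty$, and $\sup_n|f_n|_v\rho^n$ otherwise. These norms are submultiplicative, and
$|f_n|_v\le\rho^{-n}\|f\|_\rho$. For series in $t$ we take $\rho=1/2$ at $\infty$ and
$\rho=p^{-4}$ at $p$. Then
\begin{equation}\label{eq:lognorm}
 \|1+t\|_\rho\le2,\qquad
 \|\log(1+t)\|_\rho\le\begin{cases}1&(v=\infty),\\p^{-4}&(v=p).\end{cases}
\end{equation}

\begin{lemma}\label{lem:trivial}
For $v\in S_0$ and every $\tau$, we have $\Phi_{v,\tau}\le O(1/m)+o(1)$.
\end{lemma}

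\begin{proof}
By \eqref{eq:inside} and \eqref{eq:lognorm}, the image under $\tau$ of \eqref{eq:entry2} has
absolute value at most
\[
 \rho^{-s}\,e^{O(jQ+|\gamma|\log(2Q))}\prod_i\max(1,|x_i|_v)^{\gamma_i-\beta_i}.
\]
By \eqref{eq:small}, the factor before the product is $e^{O(H/m)}$. Expand the determinant.
\end{proof}

\section{Cancellation at every embedding}\label{sec:analytic}

We improve Lemma~\ref{lem:trivial} at the places that occur in \eqref{eq:approx}. Both
improvements use the following form of the collision estimate of \cite{O,L}. Vectors carry the
sup norm.

\begin{lemma}\label{lem:collision}
Let $F_e\in\C_v^M$ be vectors indexed by a countable set of labels $e$, with weights
$\omega(e)\ge0$. Let $U\ge0$ and $0\le\eta\le1$, and suppose that at most $\eta M$ labels have
weight less than $U$. Suppose that the rows of an $M\times M$ matrix are
$R_n=\sum_ec_{n,e}F_e$, where
\[
 \sum_e|c_{n,e}|_v\,\|F_e\|\exp\omega(e)\le\exp\sigma_n .
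\]
Then $|\det|_v\le M!\,\exp\bigl(\sum_n\sigma_n-(1-\eta)MU\bigr)$.
\end{lemma}

\begin{proof}
Expand the determinant by multilinearity; the resulting series converges absolutely. A term
with a repeated label vanishes. For distinct labels $e_1,\dots,e_M$ we have
$\sum_n\omega(e_n)\ge(1-\eta)MU$. The corresponding term therefore has absolute value at most
\[
 M!\,\exp\bigl(-(1-\eta)MU\bigr)\prod_n|c_{n,e_n}|_v\,\|F_{e_n}\|\exp\omega(e_n).
\]
Now sum over all choices of labels.
\end{proof}

We shall also use the identity
\begin{equation}\label{eq:binom}
 \binom\gamma\beta\prod_i(X+Y_i)^{\gamma_i-\beta_i}
 =\sum_{\beta\le\delta\le\gamma}\binom\delta\beta Y^{\delta-\beta}
 \binom\gamma\delta X^{|\gamma|-|\delta|}.
\end{equation}
Below, $\delta$ runs over the multi-indices with $w\cdot\delta\le H$. There are at most
$(H+1)^m$ of them, and they satisfy $|\delta|\log(2Q)\le H/m$. Terms containing
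$\binom\gamma\delta$ are zero unless $\delta\le\gamma$.

\begin{proposition}[Near a target]\label{prop:target}
Suppose $\nu_v>0$. If $m$ is large in terms of $y$, $A$ and the fixed data, then for every
$\tau$
\[
 \Phi_{v,\tau}\le-\nu_v\bigl((1-\tfrac1m)A-\bar b\bigr)+O(1/m)+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Expansion of the rows.} Let $\pi\mapsto\pi'$ be the map of
Proposition~\ref{prop:centers}, and put $\varepsilon_i=x_i-\lambda_v$. The labels are the
triples $(\pi',\delta,n)$, where $\pi'$ is a value of this map and $n\ge0$. Give them the
weights
\[
 \omega(\pi',\delta,n)=\nu_v\,w\cdot\delta+n\log2 .
\]
Define the component of $F_{\pi',\delta,n}$ in column $(j,\gamma)$ to be the coefficient of
$z^n$ in
\[
 f(z)=\binom\gamma\delta(\tau b_{\pi'})^j\exp(jz)\,(z-\tau\alpha_{\pi'})^{|\gamma|-|\delta|}.
\]
Put $R=4(1+\max_{\pi\in B}|k_\pi\ell_v|)$ if $v=\infty$, and $R=p^{-2}$ if $v=p$. In the first
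case $R=O(Q)$ and $\|\exp(jz)\|_R=e^{jR}$. In the second case $\|\exp(jz)\|_R\le1$. So
\eqref{eq:inside} and \eqref{eq:small} give $\|f\|_R\le e^{O(H/m)}$, and hence
\begin{equation}\label{eq:F}
 \|F_{\pi',\delta,n}\|\le R^{-n}e^{O(H/m)}.
\end{equation}

Let $z_\pi(t)=k_\pi\ell_v+\log(1+t)$. By \eqref{eq:lognorm} and Lemma~\ref{lem:normal},
$\|z_\pi\|_\rho\le R/4$. We may therefore substitute $z_\pi$ for $z$ in $f$.
Proposition~\ref{prop:centers} gives
\[
 \tau b_\pi\,(1+t)=\tau b_{\pi'}\exp z_\pi,\qquad
 k_\pi x_i-\tau\alpha_\pi+\log(1+t)=(z_\pi-\tau\alpha_{\pi'})+k_\pi\varepsilon_i .
\]
By \eqref{eq:entry2} and \eqref{eq:binom}, row $(\pi,s,\beta)$ of the matrix of $\tau\Delta$
is therefore
\[
 \sum_{\delta\ge\beta}\ \sum_{n\ge0}\binom\delta\beta(k_\pi\varepsilon)^{\delta-\beta}\,
 \bigl([t^s]z_\pi^n\bigr)\,F_{\pi',\delta,n}.
\]

\emph{Size of the coefficients.} We have $|[t^s]z_\pi^n|_v\le\rho^{-s}(R/4)^n$, and
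\eqref{eq:approx} gives $|\varepsilon_i|_v\le e^{-\nu_v(w_i-1)}$. By \eqref{eq:F}, the norm of
the term indexed by $(\delta,n)$, multiplied by $\exp\omega$, is at most
$2^{-n}\exp(\nu_v\,w\cdot\beta+O(H/m))$. For this row we can thus take
\[
 \sigma=\nu_v\,w\cdot\beta+O(H/m)+\log\bigl(2(H+1)^m\bigr)
\]
in Lemma~\ref{lem:collision}.

\emph{Counting labels.} Put $U=\nu_vAH$. A label of weight less than $U$ has
$w\cdot\delta<AH$ and $n\le2\nu_vH$. By \eqref{eq:counts}, the number of such labels divided
by $M$ has upper limit, as $H\to\infty$, at most
\[
 O\Bigl(\frac{Q^r(m+1)v_0}{Z}\Bigl(\frac A\theta\Bigr)^m\Bigr)
 =O\bigl(m^2(A/y^{r+1})^m\bigr).
\]
By \eqref{eq:A} this is less than $1/m$ for large $m$. Lemma~\ref{lem:collision} with
$\eta=1/m$ gives the stated bound for $\log|\tau\Delta|_v/(MH)$. Since $J_i\ge0$, the bound
also holds for $\Phi_{v,\tau}$.
\end{proof}

\begin{proposition}[Near infinity]\label{prop:infinity}
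Suppose $\nu'_v>0$. If $m$ is large in terms of $y$, $A'$ and the fixed data, then for every
$\tau$
\[
 \Phi_{v,\tau}\le-\nu'_v\bigl((1-\tfrac1m)A'-\bar b\bigr)+O(1/m)+o(1).
\]
\end{proposition}

\begin{proof}
\emph{Expansion of the rows.} Here $|x_i|_v\ge1$. In the matrix of $\tau\Delta$, multiply
column $(j,\gamma)$ by $\prod_ix_i^{-\gamma_i}$ and row $(\pi,s,\beta)$ by
$\prod_ix_i^{\beta_i}$. The new determinant has absolute value $\exp(MH\Phi_{v,\tau})$. Its
entries are
\[
 \binom\gamma\beta[t^s]\ (\tau b_\pi)^j(1+t)^j\prod_i
 \Bigl(k_\pi+\frac{\log(1+t)-\tau\alpha_\pi}{x_i}\Bigr)^{\gamma_i-\beta_i}.
\]
The labels are now the triples $(k,j',\delta)$, where $k$ is a value of $k_\pi$ on $B$ and
$0\le j'\le H/w_0$. Their weights are $\omega=\nu'_v\,w\cdot\delta$. Define the component of
$F_{k,j',\delta}$ in column $(j,\gamma)$ to be $\binom\gamma\delta k^{|\gamma|-|\delta|}$ if
$j=j'$, and zero otherwise. Then $\|F_{k,j',\delta}\|\le e^{O(H/m)}$. By \eqref{eq:binom}, row
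$(\pi,s,\beta)$ equals
\[
 \sum_{j'}\sum_{\delta\ge\beta}\binom\delta\beta\prod_ix_i^{\beta_i-\delta_i}\cdot
 \Bigl([t^s]\,(\tau b_\pi)^{j'}(1+t)^{j'}
 \bigl(\log(1+t)-\tau\alpha_\pi\bigr)^{|\delta|-|\beta|}\Bigr)F_{k_\pi,j',\delta}.
\]

\emph{Size of the coefficients.} By \eqref{eq:inside}, \eqref{eq:small} and
\eqref{eq:lognorm}, the binomial coefficient and the coefficient of $t^s$ are both at most
$e^{O(H/m)}$ in absolute value. Also $|x_i|_v^{-1}\le e^{-\nu'_v(w_i-1)}$. For this row we can
thus take
\[
 \sigma=\nu'_v\,w\cdot\beta+O(H/m)+(m+1)\log(H+1).
\]

\emph{Counting labels.} Put $U=\nu'_vA'H$. A label of weight less than $U$ has
$w\cdot\delta<A'H$. There are $O(Q)$ choices of $k$ and at most $H/w_0+1$ choices of $j'$. By
\eqref{eq:counts}, the number of such labels divided by $M$ has upper limit at most
\[
 O\Bigl(\frac{Q(m+1)v_0}{w_0Z}\Bigl(\frac{A'}\theta\Bigr)^m\Bigr)=O\bigl(m(A'/y)^m\bigr).
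\]
By \eqref{eq:A} this is less than $1/m$ for large $m$. Apply Lemma~\ref{lem:collision} with
$\eta=1/m$.
\end{proof}

\section{The end of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At each $v\in S_0$ use Proposition~\ref{prop:target} if $\nu_v>0$,
Proposition~\ref{prop:infinity} if $\nu'_v>0$, and Lemma~\ref{lem:trivial} otherwise. Average
over the embeddings, sum over $S_0$, and compare with Lemma~\ref{lem:arith}. For every large
$m$ this gives
\[
 \nu\bigl((1-\tfrac1m)A-\bar b\bigr)+\nu'\bigl((1-\tfrac1m)A'-\bar b\bigr)
 \le1-\bar b+O(1/m)+o(1).
\]
Let $H\to\infty$, so that $\bar b\to m\theta/(m+1)$. The resulting inequality no longer
involves the $x_i$, and its implied constant does not depend on $m$. Letting $m\to\infty$, we
obtain
\[
 \nu(A-\theta)+\nu'(A'-\theta)\le1-\theta .
\]
This holds for all $A,A'$ as in \eqref{eq:A}. Therefore
\[
 \nu\,(y^{r+1}-y^{r+2})+\nu'\,(y-y^{r+2})\le1-y^{r+2}
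\]
for every rational $y<1$ close to $1$. Divide by $1-y$ and let $y\to1$. We get
$\nu+(r+1)\nu'\le r+2$, which contradicts \eqref{eq:violation}.
\end{proof}

\section{Remarks}

\begin{remark}[Partly restricted denominators]
Let $\xi=\alpha+\log a$ be real and irrational, and let $r$ be the rank of the set of
conjugates of $(\alpha,a)$. Fix $\sigma\in[0,1]$ and a finite set of primes. Consider reduced
fractions $n/q$ for which the part of $q$ composed of these primes is at least $q^\sigma$.
Theorem~\ref{thm:main} gives
\[
 |\xi-n/q|\ge q^{-1-(r+1)(1-\sigma)-\epsilon}
\]
with finitely many exceptions. This improves on the exponent $2$ as soon as
$\sigma>r/(r+1)$.
\end{remark}

\begin{remark}[Where the loss remains]
Proposition~\ref{prop:infinity} needs all of $x_1,\dots,x_m$ to be large at the same place. A
prime that divides the denominator of only one $x_i$ gives no cancellation in this argument.
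This is why $S'$ must be fixed in advance, and why the rank still appears in
Corollary~\ref{cor:main}(1).
\end{remark}

\end{document}
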